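\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\scrE}{\mathscr{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
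\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hht}{ht}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\E}{\mathbb{E}}

\begin{document}
\title[Ranks of elliptic curves with a cyclic isogeny]{Ranks of elliptic curves over the rationals \\ with a cyclic isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in order of height, half of the elliptic curves over the rationals with a cyclic isogeny of degree $6$, $8$, or $9$ have rank $0$ and half have rank $1$, and that their average rank is $1/2$. The main step is a uniform version of Smith's theorem for quadratic twists far smaller than the conductor. We use the recently announced zero-free half-plane for Dedekind zeta functions and the recent $2$-converse theorem.
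\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and setup}

An elliptic curve $E$ over $\Q$ has exactly one equation $y^2=x^3+Ax+B$ with $A,B\in\Z$ for which no prime $\ell$ satisfies both $\ell^4\mid A$ and $\ell^6\mid B$. Its \defi{height} is $\hht(E)=\max(4|A|^3,27B^2)$. Write $\scrE_N(X)$ for the set of curves of height at most $X$ with a cyclic $N$-isogeny over $\Q$. The growth of $\#\scrE_N(X)$ is now well understood, through the work of Boggess--Sankar \cite{BoS}, Molnar--Voight \cite{MV}, and others; see Darda--Han \cite{DH} for a geometric account.

Such a count is the starting point for finer statistics, above all the distribution of the rank. The \defi{minimalist conjecture} predicts that half of the curves have rank $0$ and half have rank $1$. For families ordered by height in which the $j$-invariant varies, the known results are mostly upper bounds for the average rank. Bhargava--Shankar \cite{BSh} treat all curves, and Bhargava--Ho \cite{BH} treat curves with a point of order $2$ or $3$. Cho--Jeong--Park \cite{CJP} treat many level structures, assuming the Riemann hypothesis for elliptic curve $L$-functions. For the quadratic twists of a \emph{fixed} curve much more is known. Smith \cite{SmithI,Smith} proved that the $2^\infty$-Selmer corank $r_\infty$ is $0$ for half of them and $1$ for the other half.

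Molnar and Voight count curves one twist class at a time, and this shows how far Smith's theorem reaches. If $E_0$ has least height in its class, then the class contributes the twists $E_0^d$ with $d$ squarefree and $|d|\le D=(X/\hht(E_0))^{1/6}$. For $N\ge10$, finitely many classes account for all but an arbitrarily small part of $\scrE_N(X)$, so Smith's theorem applies. For $6\le N\le9$ we have $\#\scrE_N(X)\asymp X^{1/6}\log X$, and \emph{every twist class has density zero}. To reach almost all curves in these families, one must allow $D$ to be an arbitrarily small power of the conductor of $E_0$.

\subsection{Results}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $N\in\{6,8,9\}$. There is $c>0$ such that for $r=0$ and $r=1$,
\[
\frac{\#\{E\in\scrE_N(X): r_\infty(E)=r\}}{\#\scrE_N(X)}=\frac12+O\bigl((\log X)^{-c}\bigr).
\]
The average of $r_\infty$ over $\scrE_N(X)$ is also $1/2+O((\log X)^{-c})$.
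\end{theorem}

Since the rank is at most $r_\infty$, asymptotically at least half of these curves have rank $0$ and almost all have rank at most $1$. The $2$-converse theorem \cite{OAI} states that if $r_\infty(E)\le1$, then the rank and the analytic rank of $E$ both equal $r_\infty(E)$ and its Tate--Shafarevich group is finite. Adding the cases that follow from Smith's theorem, we obtain the following.

\begin{corollary}\label{cor:main}
Let $N=6$ or $N\ge8$, and suppose that some elliptic curve over $\Q$ has a cyclic $N$-isogeny. In order of height, half of such curves have rank $0$ and half have rank $1$. For $100\%$ of them the rank equals the analytic rank and the Tate--Shafarevich group is finite. For $N=6,8,9$ the average rank is $1/2$.
\end{corollary}

For $N=6,8,9$ we know of no earlier unconditional bound for the average rank. For example, $3$-isogeny descent \cite{BKLS} bounds it in each twist class when $3\mid N$, but that bound is typically of size $\sqrt{\log\log N_E}$, where $N_E$ is the conductor.

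Theorem \ref{thm:main} rests on a uniform form of Smith's theorem. Write $\omega(n)$ for the number of primes dividing $n$.

\begin{theorem}\label{thm:twist}
There is an absolute constant $\delta>0$ with the following property. Let $D\ge3$, and let $E$ be an elliptic curve over $\Q$ without CM such that
\[
\dim\Sel_2(E)+\omega(N_E)+\log\log N_E\le(\log D)^\delta .
\]
If $E(\Q)[2]\ne0$, suppose that $E$ has at most $\delta\log\log D$ primes of additive reduction. If $\#E(\Q)[2]=2$, suppose also that $\ord_\ell j(E)$ is negative and odd for some odd prime $\ell$. Then for $r=0$ and $r=1$, the proportion of squarefree $d$ with $|d|\le D$ that satisfy $r_\infty(E^d)=r$ is
\[
1/2+O\bigl((\log D)^{-\delta}\bigr),
\]
with an absolute implied constant.
\end{theorem}

The basic plan is Smith's \cite{SmithI}. One arranges the twists in grids, expresses an iterated difference of Cassels--Tate pairings as a Frobenius symbol, and shows that the symbol is nontrivial using iterated commutators. For the first difference, see also Morgan \cite{Morgan}. The new difficulty is that the Selmer groups are large and have no prescribed structure. We describe them by a short presentation of a Galois group, in the style of Koch \cite{Koch}. We then prove equidistribution only for the high $2$-adic digits of the pairing, two Selmer classes at a time. This suffices to make the $2^k$-Selmer rank decay geometrically in $k$ until it is at most $1$.

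Both theorems use the fact that no Dedekind zeta function vanishes for $\operatorname{Re}s>31/32$ (Theorem \ref{thm:qrh}). This and the $2$-converse were announced in 2026, and a reader who prefers to may treat them as hypotheses. The $2$-converse is needed only for Corollary \ref{cor:main}. We do not settle the cases $N\le5$ and $N=7$; Remark \ref{rem:seven} says what is missing for $N=7$.

\subsection{Contents}

Section \ref{sec:alg} describes how Selmer groups and their pairings vary over a grid of twists. Section \ref{sec:an} lists the analytic results that we quote. We prove Theorem \ref{thm:twist} in section \ref{sec:twist}, and deduce Theorem \ref{thm:main} and Corollary \ref{cor:main} in section \ref{sec:fam}.

\section{Elliptic curves and Selmer groups}\label{sec:alg}

In this section, we compute iterated differences of the Cassels--Tate pairing. Implied constants are absolute until section \ref{sec:fam}, and all cochains are continuous. Our reference for Galois cohomology is \cite{NSW}.

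\subsection{The Cassels--Tate pairing}

Let $E$ be an elliptic curve over $\Q$ without CM. Let $T$ be its $2$-adic Tate module, $V=T\otimes\Q$, and $e$ the Weil pairing. The image of $G_\Q$ contains $1+32\End(T)$, by Rouse--Zureick-Brown \cite[Corollary 1.3]{RZB}. We identify the Tate module of $E^d$ with $T$, the action being multiplied by the character $\chi_d$ of $\Q(\sqrt d)$. We write $\partial$ for the coboundary, so $\partial\mu(g)=(g-1)\mu$ for $\mu\in V$.

Let $\Sel(E)\subseteq H^1(G_\Q,V/T)$ be the $2^\infty$-Selmer group. At places other than $2$ its local condition is triviality, and at odd primes of good reduction every unramified class is trivial. Let $r_k(E)$ be the largest $r$ such that $(\Z/2^k)^r$ embeds in $\Sel(E)$. These numbers decrease to $r_\infty(E)$. If $\Sigma$ is a finite set of places containing $2$, $\infty$ and the bad primes, and $G_\Sigma$ is the Galois group of the maximal extension unramified outside $\Sigma$, then
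\begin{equation}\label{eq:sel2}
r_1(E)\le\dim\Sel_2(E)\le\dim H^1(G_\Sigma,E[2])\le\dim\Sel_2(E)+O(\#\Sigma).
\end{equation}

Suppose that $f$ is a $3$-cocycle on $G_\Sigma$ with values in $\Q_2/\Z_2(1)$, and that $f=\partial h_v$ on the local Galois group $G_v$ for each $v\in\Sigma$. Then $f=\partial h$ on $G_\Sigma$ for some $h$, and $\tr(f,(h_v))=\sum_v\inv_v(h_v-h)$ does not depend on $h$. Given $\alpha,\beta\in\Sel(E)$, choose cochains $z,z'\colon G_\Sigma\to V$ lifting cocycles that represent them. For $v\in\Sigma$ choose a cocycle $z_v\colon G_v\to V$ congruent to $z$ modulo $T$, with class in the Kummer image if $v=2$. Up to a sign convention, the Cassels--Tate pairing is
\begin{equation}\label{eq:ct}
\langle\alpha,\beta\rangle=\tr\bigl(\partial z\cup z',\ ((z-z_v)\cup z')_{v\in\Sigma}\bigr),
\end{equation}
with cup products read modulo $\Z_2(1)$ \cite{Flach}. It is bilinear and alternating \cite{Cassels}.

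One degenerate situation has to be excluded.

\begin{definition}\label{def:generic}
The curve $E$ is \defi{generic} if $E[2]$ is irreducible, or if there is no nonzero homomorphism $\psi\colon G_\Q\to\F_2$ with the following property: for every odd prime $p$ there is $\lambda_p\in\Q_2$ such that
\[
\psi(g)\equiv\lambda_p\det(g-1\mid V)\pmod{2\Z_2}\qquad\text{for all }g\in G_p.
\]
\end{definition}

\subsection{Grids and cells}\label{sec:grid}

Let $S$ be a finite set of places containing $2$, $\infty$ and the bad primes of $E$. Let $\cP_1,\dots,\cP_M$ be disjoint finite nonempty sets of primes outside $S$ whose Frobenius elements act on $E[128]$ as $\pm1$. In particular these primes are $1$ modulo $4$. We call $\cX=\prod_i\cP_i$ a \defi{grid}, and identify $x\in\cX$ with the integer $x_1\cdots x_M$. Put $\cP=\bigcup_i\cP_i$ and $\Sigma=S\cup\cP$, and let
\begin{equation}\label{eq:n}
n\ge M+\#S+\dim H^1(G_S,E[2]).
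\end{equation}
Then $r_1(E^x)=O(n)$ for all $x\in\cX$.

Two points $x,x'$ that differ in exactly $m$ coordinates span an \defi{$m$-cube} with $2^m$ vertices. For a set $J$ of these coordinates, $\Delta_Jf$ denotes the iterated difference of a function $f$ at $x$ in the directions $J$. We say that $f$ has \defi{degree $<m$} if $\Delta_Jf=0$ whenever $\#J\ge m$. We call a function with values in a $\Z_2$-lattice \defi{regular} if every $\Delta_Jf$ is divisible by $2^{\#J}$ in that lattice. Regular functions are closed under sums, products and limits, and $x\mapsto\chi_x(g)\in\Z_2$ is regular for each $g$.

Let $K=\Q(E[2])$. Let $\Gamma$ be the Galois group over $\Q$ of the maximal pro-$2$ extension of $K$ unramified outside $\Sigma$. For $p\in\cP$ fix a Frobenius element $\sigma_p$ and a generator $\tau_p$ of tame inertia.

The module $\F_2[\Gal(K/\Q)]$ has at most six composition factors, each $\F_2$ or $E[2]$. By Shapiro's lemma, the quadratic characters of $K$ unramified outside $S$ therefore form a space of dimension $O(n)$. By Burnside's basis theorem, $\Gamma$ is generated by the $\tau_p$ together with a set $\cG$ of $O(n)$ elements that surjects onto $\Gal(K/\Q)$. We include in $\cG$ a bounded number of generators for the image of each $G_v$, $v\in S$. Let $\cF$ be the free profinite group on $\cG$ and the $\tau_p$, and let $\cR=\ker(\cF\to\Gamma)$. Lift each $\sigma_p$ to $\cF$, and put $w_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}\in\cR$.

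\begin{lemma}\label{lem:pres}
There is a set $\cW\subseteq\cR$ of size $O(n)$ with the following property. Let $U$ be a finite $\Gamma$-module whose composition factors occur in $E[2]$. Then every cocycle $\cF\to U$ that vanishes on $\cW$ and on all $w_p$ factors through $\Gamma$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the space of equivariant homomorphisms $\cR\to E[2]$ that kill all $w_p$. Transgression maps $\mathcal K$ to $H^2(\Gamma,E[2])$, which injects into $H^2(G_\Sigma,E[2])$. The image is locally trivial at each $p\in\cP$, because $w_p$ is the defining relation of the tame Galois group. By Poitou--Tate duality, the image has dimension at most $2\#S+\dim H^1(G_S,E[2])$. The kernel consists of restrictions of cocycles on $\cF$, so its dimension is at most $2\#\cG+2\#\cP-\dim H^1(G_\Sigma,E[2])$. The Greenberg--Wiles formula gives $\dim H^1(G_\Sigma,E[2])\ge2\#\cP-1$. Hence $\dim\mathcal K=O(n)$.

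Choose $\cW$ so that no nonzero element of $\mathcal K$ vanishes on it. A cocycle as in the statement restricts to an equivariant homomorphism on $\cR$. If its image were nonzero, then a simple quotient of that image would embed in $E[2]$, contradicting the choice of $\cW$.
\end{proof}

Let $\bu=((u_g)_{g\in\cG},(\mu_i)_{i\le M})$ be a tuple of elements of $V$. For $x\in\cX$, let $\zeta_x=\zeta^\bu_x\colon\cF\to V$ be the cocycle for the $\chi_x$-twisted action with
\[
\zeta_x(g)=u_g\quad(g\in\cG),\qquad\zeta_x(\tau_p)=(\chi_x(\tau_p)-1)\mu_i\quad(p\in\cP_i).
\]
If $\bu\in\mathcal U=T^{\cG}\times(\frac12T)^M$, then $\zeta_x$ has values in $T$, and $x\mapsto\zeta_x(w)$ is regular in $\frac12T$ for each $w\in\cF$. Define a linear map $O_x\colon\mathcal U\to T^{\cW}\times T^M$ by
\[
O_x(\bu)=\bigl((\zeta_x(w))_{w\in\cW},\ ((\zeta_x-\partial\mu_i)(\sigma_{x_i}))_{i\le M}\bigr).
\]
For $k\ge1$, a \defi{cell of level $k$} is a nonempty level set of the function
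\begin{equation}\label{eq:cell}
x\longmapsto\bigl((\chi_x(g))_{g\in\cG},\ (\chi_x(\sigma_{x_i}))_{i\le M},\ O_x\bmod2^k\bigr).
\end{equation}
There are $2^{O(kn^2)}$ such cells, and they refine the cells of lower level. The signs in \eqref{eq:cell} have degree $<3$ as functions to the group $\{\pm1\}$, and $\Delta_JO_x$ is divisible by $2^{\#J-2}$. So \eqref{eq:cell} has degree $<k+2$.

\begin{lemma}\label{lem:cell}
For each cell $Y$ of level $k$ there is a submodule $\mathcal U_Y\subseteq\mathcal U$ such that the following hold for all $x\in Y$.
\begin{enumerate}
\item If $\bu\in\mathcal U_Y$, then $\zeta_x\bmod2^kT$ factors through $\Gamma$ and equals $\partial\mu_i$ on $G_{x_i}$.
\item The map $\bu\mapsto2^{-k}\zeta_x\bmod T$ sends $\mathcal U_Y$ onto $\Sel(E^x)[2^k]$, and its kernel is independent of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $O_x(\bu)\equiv0\pmod{2^k}$. If $p\in\cP$ does not divide $x$, then $\zeta_x(w_p)=0$. If $p=x_i$, then $\zeta_x-\partial\mu_i$ vanishes modulo $2^kT$ on $\sigma_p$ and $\tau_p$, hence on $w_p$. So Lemma \ref{lem:pres} gives (a), and the resulting class satisfies the Selmer conditions outside $S$. For $v\in S$, the restrictions to $G_v$ of $\chi_x$ and of $\zeta_x\bmod2^kT$ are determined by their values on $\cG$, so they do not depend on $x\in Y$. Let $\mathcal U_Y$ consist of those $\bu$ that also satisfy the Selmer conditions at $S$.

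Each class in $\Sel(E^x)[2^k]$ is represented by a cocycle $\Gamma\to2^{-k}T/T$. This cocycle vanishes on $\tau_p$ for $p\nmid x$, and on $G_{x_i}$ it is the coboundary of an element of $2^{-k-1}T/T$. This proves surjectivity. Finally, $\bu$ is in the kernel exactly when some $\mu\in V$ satisfies $u_g\equiv(g-1)\mu$ and $2\mu_i\equiv2\mu$ modulo $2^kT$ for all $g\in\cG$ and all $i$. This condition does not depend on $x\in Y$.
\end{proof}

We may therefore identify the groups $\Sel(E^x)[2^k]$, $x\in Y$, with one group $\Sel_Y$, which carries a pairing $\langle\ ,\ \rangle_x$ for each $x\in Y$.

\subsection{Differences of the pairing}

\begin{prop}\label{prop:cube}
Let $k>50$ and $M\ge2^{204}(k+51)$. Let $Y$ be a cell of level $k$ containing a point $x$ with $E^x$ generic. Let $\alpha,\beta\in\Sel_Y$ generate a group isomorphic to $(\Z/2^k)^2$, let $20\le j\le50$, and put
\[
\phi(x)=2^{k-j}\langle\alpha,\beta\rangle_x\qquad(x\in Y).
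\]
After renumbering the coordinates, there is an $m$ with $k+2\le m\le k+51$ as follows.

Fix any $x_{m+1},\dots,x_M$, and let $S'$ be $S$ together with these primes. The points of $Y$ with these coordinates split into $2^{O(kn)}$ \defi{pieces}, each a level set of a function of degree $<m$ on $\cP_1\times\dots\times\cP_m$. There is a subgroup $\Gamma'\le\Gamma$ of index at most $16$, and for each $y=(p_i,p_i')_{i<m}\in\prod_{i<m}\cP_i^2$ there is a function $f_y\colon\Gamma\to\{0,\pm1\}$, with these properties.
\begin{enumerate}
\item The function $f_y$ is invariant under conjugation by $\Gamma'$. It factors through a quotient of order $2^{O(2^m)}$ that is unramified outside $S'$ and the primes of $y$.
\item If the $m$-cube $(p_i,p_i')_{i\le m}$ lies in a piece, then
$\exp(2\pi i\,\Delta_{\{1,\dots,m\}}\phi)=f_y(\sigma_{p_m})f_y(\sigma_{p_m'})$.
\item Let $p_i,p_i',p_i''\in\cP_i$ be distinct for each $i<m$. The product of the $f_y$ over the $2^{m-1}$ tuples $y=(p_i,p_i^*)_{i<m}$ with $p_i^*\in\{p_i',p_i''\}$ has mean zero on $\Gamma$.
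\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: choice of lattice.} Choose elements of $\mathcal U_Y$ that represent $\alpha$ and $\beta$. Let $\mu_i$ and $\nu_i$ be their last $M$ coordinates, and let $Z_x=(\zeta_x,\eta_x)$ be the pair of associated cocycles. There are $2^{204}$ possibilities for $(\mu_i,\nu_i)$ modulo $2^{50}T^2$, so we may suppose that the first $k+51$ agree. Subtract $\partial(\mu_1,\nu_1)$ from $Z_x$. This preserves $\alpha$, $\beta$ and Lemma \ref{lem:cell}(a), and changes the coordinates by an amount independent of $x\in Y$. Now $Z_x$ has values in $\frac12T^2$, and
\begin{equation}\label{eq:small}
\mu_i,\nu_i\in2^{50}T\qquad(i\le k+51).
\end{equation}

Let $\cM$ be the $\Z_2$-span of the values of $Z_x$. It is the $\Gamma$-module generated by the values on the generators of $\cF$, so it is independent of $x\in Y$. We have $\End(T)\cM=T\otimes L$ for some submodule $L\subseteq\Q_2^2$. If $L$ did not contain $\Z_2^2$, then a primitive combination of $\zeta_x$ and $\eta_x$ would have values in $2T$. The same combination of $\alpha$ and $\beta$ would then be killed by $2^{k-1}$, which is impossible. Hence $\cM\supseteq32T^2$.

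Choose a minimal lattice of the form $T'\otimes L'$, with $T'\subset V$ stable under $\Gamma$, such that $\cM\subseteq T'\otimes L'\subseteq\frac12T^2$. Changing $(\alpha,\beta)$ by $\mathrm{SL}_2(\Z_2)$ does not change $\phi$, so we may suppose that this lattice is $T'\oplus2^{s}T'$ with $s\ge0$. Let $e'=2^{-t}e$ be the multiple of $e$ that is perfect on $T'$. From $32T\subseteq2^sT'\subseteq T'\subseteq\frac12T$ we get $-2\le s+t\le10$. Put
\[
m=k+j-s-t-1,
\]
which lies in the required range. From now on replace $\eta_x$ and $\nu_i$ by $2^{-s}\eta_x$ and $2^{-s}\nu_i$, so that $\cM\subseteq T'^2$. All congruences modulo $2^kT$ or $2^{50}T$ above now give congruences modulo $2T'$. We denote reduction modulo $2T'$ by a bar. The elements $\sigma_p$, $p\in\cP$, act trivially on $\bar T'$.

\emph{Step 2: nondegeneracy.} Consider the quadratic form $q(u,u')=e'(u,u')$ on $T'^2$, which is the determinant of a $2\times2$ matrix. A linear space of singular $2\times2$ matrices has a common kernel or has all its images in one line. If $q$ vanished on $\bar\cM$, we could therefore shrink $L'$ or $T'$. So $q$ is nonzero on $\bar\cM$.

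We claim that the polar form of $q$ is also nonzero on $\bar\cM$. Otherwise $q$ is a nonzero invariant linear form on $\bar\cM$, so $E[2]$ is reducible. Take $x\in Y$ with $E^x$ generic. Then $\psi=q\circ\bar Z_x$ is a nonzero homomorphism. For each odd $p$, local triviality gives $Z_x\equiv\partial\mu\pmod{2T'^2}$ on $G_p$ for some $\mu\in V^2$. Thus $\psi(g)\equiv q(\mu)\det(g-1)$ on $G_p$, contrary to genericity. The claim follows, and so for every $x\in Y$ there are $g_0,h_0\in\Gamma$ with
\begin{equation}\label{eq:polar}
e'(\bar\zeta_x(g_0),\bar\eta_x(h_0))+e'(\bar\zeta_x(h_0),\bar\eta_x(g_0))=1.
\end{equation}

\emph{Step 3: the pieces.} Fix $x_{m+1},\dots,x_M$. By \eqref{eq:small}, $\bar Z=\bar Z_x$ is now independent of $x$, and $x\mapsto Z_x(w)$ is regular in $T'^2$ for each $w\in\cF$. Let $\Gamma'=\{g:\bar Z(g)=0\}$. Divide $Y$ into pieces according to the values of
\begin{equation}\label{eq:piece}
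\begin{gathered}
Z_x(w)\bmod2^m\quad(w\in\cW),\qquad Z_x(\sigma_{x_i})\bmod2^m\quad(i>m),\\
Z_x(\sigma_{x_i})\bmod2^{m-1}\quad(i\le m).
\end{gathered}
\end{equation}
These functions have degree $<m$, as does \eqref{eq:cell}.

Take an $m$-cube $(p_i,p_i')_{i\le m}$ in a piece. Let $\chi_i\colon\Gamma\to\F_2$ be the character of $\Q(\sqrt{p_ip_i'})$. By \eqref{eq:cell}, each $\chi_i$ vanishes on $G_v$ for $v\in S'$, and $\chi_i(\sigma_{p_m})=\chi_i(\sigma_{p_m'})=0$ for $i<m$. Let $\epsilon_i$ be the function on the cube equal to $0$ where $x_i=p_i$ and to $2$ where $x_i=p_i'$. The ring $\Lambda$ of regular $\Z_2$-valued functions on the cube has the basis $\epsilon_J=\prod_{i\in J}\epsilon_i$, and the coefficient of $\epsilon_J$ in $f$ is $2^{-\#J}\Delta_Jf$. Moreover
\[
\Lambda/2\Lambda=\F_2[\epsilon_1,\dots,\epsilon_m]/(\epsilon_1^2,\dots,\epsilon_m^2),
\]
and the function $x\mapsto\chi_x(g)$ reduces to $\prod_i(1+\chi_i(g)\epsilon_i)$.

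Let $U=\bar T'\otimes\Lambda/(2,\epsilon_m)$ with this twisted action, and let $U_0=\epsilon_1\cdots\epsilon_{m-1}U$. Define an invariant pairing $U\times U\to\F_2$, written $(\ ,\ )$, by applying $e'$ and taking the coefficient of $\epsilon_1\cdots\epsilon_{m-1}$. Write the reductions of the families $(\zeta_x)$ and $(\eta_x)$ modulo $2\Lambda$ as $a+\epsilon_ma'$ and $b+\epsilon_mb'$, where $a,a',b,b'\colon\cF\to U$.

The pair $A=(a,b)$ is a cocycle that depends only on $y$, and it vanishes on $\tau_p$ for $p\in\Sigma\setminus S'$. Reading off coefficients from \eqref{eq:piece} and Lemma \ref{lem:cell}(a), we find:
\begin{itemize}
\item $A(w)=0$ for $w\in\cW$;
\item $A=\bar Z\otimes1$ on $\cG$, and on $\sigma_{x_i}$ and $\tau_{x_i}$ for $i>m$;
\item $A(\sigma_p)\in\epsilon_iU^2$ for $p\in\{p_i,p_i'\}$ with $i<m$;
\item $A(\sigma_p)\in U_0^2$ for $p\in\{p_m,p_m'\}$.
\end{itemize}
In the third case $A(w_p)=\epsilon_iA(\sigma_p)=0$. For $p\in\cP\cap S'$ we have $A(w_p)=\bar Z(w_p)\otimes1=0$. For all other $p\in\cP$, the element $\tau_p$ acts trivially on $U$, so again $A(w_p)=0$. By Lemma \ref{lem:pres}, $A$ is a cocycle on $\Gamma$. It equals $\bar Z\otimes1$ on $G_v$ for $v\in S'$.

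\emph{Step 4: the functions $f_y$.} The cocycle $a\cup b$ vanishes identically on $G_v$ for $v\in S'$. For $p\in\Sigma\setminus S'$, the functions $a$ and $b$ on $G_p$ factor through the unramified quotient $\widehat\Z$. Since $gb(h)=b(gh)-b(g)$, so does $a\cup b$. Thus $a\cup b$ is locally trivial on $\Sigma$. As $H^2(G_\Sigma,\F_2)$ injects into the sum of the local groups, $a\cup b=\partial c$ for a cochain $c$ on $G_\Sigma$. After adding quadratic characters to $c$, we may assume that $c(\tau_p)=0$ for all $p\in\Sigma\setminus S'$. Then $c$ also factors through $\widehat\Z$ on each such $G_p$.

The map $\rho_y(g)=(a(g),b(g),c(g),g|_U)$ is a homomorphism for the group law
\[
(a_1,b_1,c_1,g_1)(a_2,b_2,c_2,g_2)=(a_1+g_1a_2,\ b_1+g_1b_2,\ c_1+c_2+(a_1,g_1b_2),\ g_1g_2).
\]
It factors through $\Gamma$, and it kills $\tau_p$ if $p$ is neither in $S'$ nor a prime of $y$. Fix one choice of $c$ for each $y$. Put $f_y(g)=(-1)^{c(g)}$ if $g$ acts trivially on $U$ and $A(g)\in U_0^2$, and put $f_y(g)=0$ otherwise. If $y$ does not come from an $m$-cube in a piece, put $f_y=0$. The support of a nonzero $f_y$ is a normal subgroup. For $h\in\Gamma'$, the elements $a(h)$ and $b(h)$ have zero constant term, so they are orthogonal to $U_0$. The group law now shows that $f_y(hgh^{-1})=f_y(g)$. This proves (a).

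\emph{Step 5: the difference.} Regard $\zeta_x$ and $\eta_x$ as cochains on $G_\Sigma$ by means of a fixed continuous section $\Gamma\to\cF$. For $v\in S'$, choose a local cocycle $z_v=2^{-k}\zeta_{x,v}$ as in \eqref{eq:ct}. By the proof of Lemma \ref{lem:cell}, we can take it independent of $x\in Y$. For $p\in\Sigma\setminus S'$, define a cochain on the tame quotient of $G_p$ by $\zeta_{x,p}(\sigma_p^i\tau_p^l)=\zeta_x(\sigma_p^i\tau_p^l)$, where the right side is evaluated in $\cF$. Then $\zeta_{x,p}\equiv\zeta_x\pmod{2^kT}$. With cup products formed using $e'$, we claim that
\begin{equation}\label{eq:phi}
\phi(x)=\tr\Bigl(2^{-m-1}\bigl(\partial\zeta_x\cup\eta_x,\ ((\zeta_x-\zeta_{x,v})\cup\eta_x)_{v\in\Sigma}\bigr)\Bigr).
\end{equation}
Indeed, apply \eqref{eq:ct} with $z=2^{-k}\zeta_x$ and $z'=2^{s-j}\eta_x$. If $p\nmid x$, then $\zeta_{x,p}$ is a cocycle, as \eqref{eq:ct} requires. If $p=x_i$ with $i\le m$, then $z'$ has values in $T$ on $G_p$, by \eqref{eq:small} and Lemma \ref{lem:cell}(a). So the local cochains at $p$ in \eqref{eq:ct} and \eqref{eq:phi} are both zero.

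All the cochains in the inner parentheses of \eqref{eq:phi} are regular on the cube. To find $\Delta_{\{1,\dots,m\}}\phi$, we may therefore reduce them modulo $2\Lambda$, take the coefficient of $\epsilon_1\cdots\epsilon_m$, and apply $\tr$ with $\F_2$ identified with $\frac12\Z/\Z$. The family $(\zeta_{x,v})$ reduces to $a+\epsilon_ma_v'$, where $a_v'=0$ for $v\in S'$ and $a_v'$ factors through $\widehat\Z$ otherwise. The family $(\partial\zeta_x)$ reduces to $\epsilon_m(\partial a'+\chi_m\cup a)$. Hence
\[
\Delta_{\{1,\dots,m\}}\phi=\tr\bigl((\partial a'+\chi_m\cup a)\cup b,\ ((a'+a_v')\cup b)_v\bigr).
\]
The global component is $\partial(a'\cup b+\chi_m\cup c)$, so
\[
\Delta_{\{1,\dots,m\}}\phi=\sum_{v\in\Sigma}\inv_v(a_v'\cup b+\chi_m\cup c).
\]
For $v\in S'$ the cocycle is zero. For $v\notin S'\cup\{p_m,p_m'\}$ it is inflated from $\widehat\Z$, so it has invariant zero. For $p\in\{p_m,p_m'\}$, both $a$ and $b$ map $G_p$ into $U_0$. So $a\cup b=0$ on $G_p$, and $c$ is an unramified character there. Then $a_p'\cup b$ is a cocycle inflated from $\widehat\Z$, and $\inv_p(\chi_m\cup c)=c(\sigma_p)/2$. Since $\sigma_p$ is in the support of $f_y$, this proves (b).

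\emph{Step 6: commutators.} In (c) we may assume that no $f_y$ is zero. Write $t_i=\tau_{p_i'}$, take $g_0,h_0$ from \eqref{eq:polar}, and put
\[
\xi=\bigl[\,[t_{m-2},[\dots,[t_1,g_0]\dots]],\ [t_{m-1},h_0]\,\bigr].
\]
If $p_i^*=p_i''$ for some $i$, then $\rho_y(t_i)=1$ and so $\rho_y(\xi)=1$. For the one remaining $y$ we have $\rho_y(t_i)=(0,0,0,1+\epsilon_i)$. Thus for every $g$, the commutator $[t_i,g]$ acts trivially on $U$ and $A([t_i,g])=\epsilon_iA(g)$. The commutator of $(a_1,b_1,c_1,1)$ and $(a_2,b_2,c_2,1)$ is $(0,0,(a_1,b_2)+(a_2,b_1),1)$. So \eqref{eq:polar} gives $\rho_y(\xi)=(0,0,1,1)$. Translation by $\xi$ therefore changes the sign of the product in (c), and its mean is zero.
\end{proof}

\section{Analytic ingredients}\label{sec:an}

In this section, we state the analytic results that we quote.

\subsection{The Chebotarev density theorem}

\begin{theorem}\label{thm:qrh}
No Dedekind zeta function has a zero with $\operatorname{Re}s>31/32$.
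\end{theorem}

\begin{proof}
A proof formalized in Lean was announced by Cureton and Thorner, building on work of OpenAI; see the account in \cite[\S1]{BaS}. The full extended Riemann hypothesis is \cite[Theorem 1.1]{Liu}, where the earlier proofs are also discussed.
\end{proof}

\begin{corollary}\label{cor:cheb}
Let $F/\Q$ be Galois of degree $n_F$ and unramified at the primes not dividing the positive integer $R$. Let $f$ be a class function on $\Gal(F/\Q)$ with $|f|\le1$ and mean $\bar f$. For $y>2$,
\[
\sum_{p\le y,\ p\nmid R}f(\mathrm{Frob}_p)=\bar f\operatorname{Li}(y)+O\bigl(n_F\,y^{31/32}\log(n_FRy)\bigr).
\]
\end{corollary}

\begin{proof}
Apply Frei--Sofos--Widmer \cite[Theorem 1.1]{FSW} with Theorem \ref{thm:qrh}, and use the bound $\log|\disc F|\le n_F\log(n_FR)$ from \cite[Proposition 6]{Serre}.
\end{proof}

\subsection{Box norms}

We write $\E$ for the mean over a finite set.

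\begin{lemma}\label{lem:box}
Let $f,b_1,\dots,b_m$ be complex functions bounded by $1$ on a product of $m$ finite sets, with $b_i$ independent of the $i$th coordinate. Then
\[
\Bigl|\E_xf(x)\prod_ib_i(x)\Bigr|^{2^m}\le\E_{x,x'}\prod_{J\subseteq\{1,\dots,m\}}C^{\#J}f(x^J),
\]
where $C$ is complex conjugation, and $x^J$ agrees with $x'$ on $J$ and with $x$ elsewhere.
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality once in each variable, as in \cite{BNS}.
\end{proof}

\subsection{Divisors and integer points}

Let $\tau(n)$ be the number of positive divisors of $n$.

\begin{theorem}\label{thm:classical}
The following estimates hold.
\begin{enumerate}
\item Let $\omega_{\mathcal Q}(d)$ count the prime factors of $d$ in a set $\mathcal Q$ of primes. For $1/2\le z\le2$,
\[
\sum_{d\le D}z^{\omega_{\mathcal Q}(d)}\ll D\exp\Bigl((z-1)\sum_{p\in\mathcal Q,\ p\le D}1/p\Bigr).
\]
\item For a fixed $f\in\Z[x_1,\dots,x_r]$ and fixed $l$, the sum of $\tau(f(x))^l$ over $|x|\le Q$ with $f(x)\ne0$ is $O(Q^r(\log2Q)^{O(1)})$, with constants depending on $f$ and $l$.
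\item Suppose that a nonsingular ternary quadratic form has an integer matrix of determinant $\Delta$, whose $2\times2$ minors have greatest common divisor $\Delta_0$. The number of its primitive zeros with $|x_i|\le B_i$, where $B_i\ge1$, is
\[
\ll\tau(\Delta)\bigl(1+(B_1B_2B_3\Delta_0^{3/2}/|\Delta|)^{1/3}\bigr).
\]
\item A curve of degree at most $4$ in affine $3$-space that contains no line has at most $Q^{1/2+o(1)}$ integer points of size at most $Q$, uniformly in the curve.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is in Tenenbaum \cite[Chapter III.3]{Ten}. Part (b) is van der Corput's bound; see Landreau \cite{Lan}. Part (c) is due to Browning--Heath-Brown \cite[Theorem 6 and Corollary 2]{BHB}, and part (d) to Pila \cite{Pila}.
\end{proof}

\section{Estimates within a twist class}\label{sec:twist}

In this section, we prove Theorem \ref{thm:twist}.

\subsection{Decomposition and outline}\label{sec:boxes}

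Let $E$ and $D$ be as in Theorem \ref{thm:twist}; we may assume that $D$ is large. Put
\[
\lambda=\log\log D,\qquad\theta=1/\#\mathrm{GL}_2(\Z/128),\qquad\kappa=\theta/100,\qquad L=(\log D)^\kappa,
\]
and assume that $\delta\le\kappa/200$. Cut $(e^L,\infty)$ into consecutive intervals $(y,(1+\eta)y]$, where $\eta=(\log D)^{-2}$. Write a squarefree integer as $d=d_0p_1\cdots p_t$, where $d_0$ collects the sign and the prime factors that are at most $e^L$ or divide $N_E$.

A \defi{box} is the set of $d$ obtained by fixing $d_0$ and $t$ distinct intervals, and letting $p_i$ run over the primes of the $i$th interval that do not divide $N_E$. The box is \defi{good} if it lies in $[-D,D]$ and
\[
\omega(d_0)\le2\kappa\lambda,\qquad\lambda/2\le t\le2\lambda.
\]
We call a proportion \defi{negligible} if it is $O((\log D)^{-c})$ for an absolute $c>0$ that does not depend on $\delta$.

The squarefree $d\in[-D,D]$ outside the good boxes form a negligible proportion. Indeed, the primes allowed in $d_0$ have reciprocal sum $\kappa\lambda+O(1)$, so Theorem \ref{thm:classical}(a) handles the displayed conditions. Only $O(D\eta\lambda)$ integers $d$ have two prime factors in one interval or satisfy $|d|>D(1+\eta)^{-2\lambda}$.

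In a box the primes $p_i$ are independent. Consider a Galois field of degree at most $\exp(L^{1/2})$, unramified outside $2N_E$ and a fixed integer of size at most $D$. By Corollary \ref{cor:cheb}, the Frobenius class of $p_i$ in this field is equidistributed, up to an error $O(e^{-L/40})$ in total variation. Such errors are too small to matter below, and we omit them.

We first bound the corank on an arbitrary grid. We then show that almost every twist in a good box is generic, and finish by covering the box with grids.

\subsection{Coranks on a grid}

In this subsection the curve, the grid and $n$ are as in section \ref{sec:grid}, and $L$ is any sufficiently large number. Call the grid \defi{admissible} if $n\le L^{1/100}$, every prime in $\cP$ exceeds $e^L$, every prime in $\Sigma$ is at most $\exp(e^n)$, and $\#\cP_i\ge e^{-n}\max\cP_i$ for all $i$.

\begin{prop}\label{prop:equi}
In the situation of Proposition \textup{\ref{prop:cube}}, suppose that $\cX$ is admissible and $2^k\le L^{1/100}$. Then
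\[
\Bigl|\sum_{x\in Y}\exp(2\pi i\phi(x))\Bigr|\le\exp(-L^{1/2})\,\#\cX.
\]
\end{prop}

\begin{proof}
Fix $x_{m+1},\dots,x_M$ and a piece $Y'$. Let $\vartheta$ be the absolute value of the mean of $1_{Y'}\exp(2\pi i\phi)$ over $\cP_1\times\dots\times\cP_m$. By Lemma \ref{lem:box} and Proposition \ref{prop:cube}(b), there is a point $x$ such that
\begin{equation}\label{eq:firstbox}
\vartheta^{2^m}\le\Bigl|\E_{x'}f_y(\sigma_{x_m'})f_y(\sigma_{x_m})\prod_J1_{Y'}(x^J)\Bigr|+O(me^{n-L}),
\end{equation}
where $y=(x_i,x_i')_{i<m}$ and the error accounts for coincident coordinates. Since $Y'$ is a level set of a function of degree $<m$, the factor $1_{Y'}(x')$ can be dropped from the product. Every factor other than $f_y(\sigma_{x_m'})$ is then independent of some coordinate of $x'$.

Choose representatives $h$ for $\Gamma'\backslash\Gamma$, including $1$. Let $\Omega$ be the set of pairs $(p,h)$ with $p\le\max\cP_m$ prime, and attach to $(p,h)$ the element $h\sigma_ph^{-1}$, where $\sigma_p$ is any Frobenius element if $p\notin\cP$. Identify $\cP_m$ with the set of pairs $(p,1)$, $p\in\cP_m$; it has density at least $e^{-n}/16$ in $\Omega$. We extend the mean in \eqref{eq:firstbox} to $\Omega$ by inserting the indicator function of $\cP_m$, and apply Lemma \ref{lem:box} again. The mean in \eqref{eq:firstbox} is then at most
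\[
16e^n\Bigl(\E_{(x_i',x_i'')_{i<m}}\Bigl|\E_{(p,h)\in\Omega}\prod_yf_y(h\sigma_ph^{-1})\Bigr|^2\Bigr)^{2^{-m}},
\]
with the product over the tuples $y$ of Proposition \ref{prop:cube}(c).

Outside a proportion $O(me^{n-L})$, the primes $x_i,x_i',x_i''$ are distinct for all $i$. Parts (a) and (c) of Proposition \ref{prop:cube} then show that the mean over $h$ is a class function of $\sigma_p$ with mean zero. Its field has degree $2^{O(4^m)}$ and is ramified at $O(n)$ primes of $\Sigma$. Since $4^m\ll L^{1/50}$, Corollary \ref{cor:cheb} bounds the mean over $\Omega$ by $O(e^{-L/40})$. Hence $\vartheta\le\exp(-L^{9/10})$. Now sum over the $2^{O(kn)}$ pieces and over $x_{m+1},\dots,x_M$.
\end{proof}

\begin{prop}\label{prop:decay}
Let $\cX$ be admissible, and let $s$ be a positive integer with $s\le2^{-212}M$ and $s\le10^{-4}\log L$. The proportion of $x\in\cX$ for which $E^x$ is generic and $r_\infty(E^x)\ge2$ is $O(n(3/4)^s)$.
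\end{prop}

\begin{proof}
Put $\rho_k(x)=\max(r_k(E^x)-1,0)$. Let $k=100i+51$ with $0\le i<s$, so that Proposition \ref{prop:equi} applies at level $k$. Let $Y$ be a cell of level $k$ that contains a generic point and has density at least $\exp(-L^{1/3})$. The functions $\rho_k$ and $\rho=\rho_{k-50}$ are constant on $Y$. We claim that
\begin{equation}\label{eq:step}
\E_{x\in Y}\rho_{k+50}(x)\le\tfrac34\rho.
\end{equation}
This is clear if $\rho_k\le2\rho/3$, so suppose that $\rho_k>2\rho/3$. In particular $\rho\ge\rho_k\ge1$.

The pairing $2^{k-50}\langle\ ,\ \rangle_x$ descends to $G=\Sel_Y/\Sel_Y[2^{k-50}]$, a group of order at most $2^{50(\rho+1)}$. Let $\nu(x)$ be the number of elements of order $2^{50}$ in its kernel. By bilinearity the kernel contains the image of $2^{50}(\Sel(E^x)[2^{k+50}])$. Hence
\begin{equation}\label{eq:nu}
\rho_{k+50}(x)>2\rho/3\quad\Longrightarrow\quad\nu(x)\ge2^{50(\rho_{k+50}(x)+1)-1}\ge2^{49+33\rho}.
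\end{equation}

An element of order $2^{50}$ in $G$ lifts to some $\alpha\in\Sel_Y$ of order $2^k$. Choose a subgroup $F\simeq(\Z/2^k)^{\rho_k}$ of $\Sel_Y$ that meets $\langle\alpha\rangle$ trivially. The proportion of $x\in Y$ for which $\alpha$ lies in the kernel is at most
\[
\E_{\beta\in F/2^{50}F}\ \E_{x\in Y}\exp\bigl(2\pi i\,2^{k-50}\langle\alpha,\beta\rangle_x\bigr).
\]
The $\beta$ of order less than $2^{20}$ contribute at most $2^{-31\rho_k}$. Every other $\beta$ equals $2^{50-j}\beta'$, with $20\le j\le50$ and $\beta'\in F$ of order $2^k$. By Proposition \ref{prop:equi} its inner mean is at most $\exp(L^{1/3}-L^{1/2})\le2^{-31\rho_k}$ in absolute value. Summing over $\alpha$ gives
\[
\E_{x\in Y}\nu(x)\le2^{50(\rho+1)-30\rho_k}\le2^{50+30\rho}.
\]
By \eqref{eq:nu}, we have $\rho_{k+50}>2\rho/3$ on at most a proportion $2^{1-3\rho}\le1/4$ of $Y$. As $\rho_{k+50}\le\rho$ everywhere, \eqref{eq:step} follows.

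The cells of density less than $\exp(-L^{1/3})$ have total density at most $\exp(-L^{1/4})$. The union $\cX_k$ of the cells of level $k$ that contain a generic point decreases with $k$. Starting from $\rho_1=O(n)$ and applying \eqref{eq:step} for $i=0,\dots,s-1$, we find that $\rho_{100s+1}1_{\cX_{100s-49}}$ has mean $O(n(3/4)^s+n\exp(-L^{1/4}))$ on $\cX$. The first term dominates, and the result follows.
\end{proof}

\subsection{Generic twists}

We return to the setting of section \ref{sec:boxes}. Put $K_1=\Q(E[128])$, and let $a_p$ be the trace of Frobenius of $E$ at $p$.

\begin{lemma}\label{lem:generic}
In a good box, the proportion of $d$ for which $E^d$ is not generic is negligible.
\end{lemma}

\begin{proof}
We may assume that $E(\Q)[2]\ne0$. Let $\cA$ be the set of $i$ with $p_i\equiv1$ and $a_{p_i}\equiv2\pmod4$. Let $\cB$ be the set of $i$ with $p_i\equiv3$ and $a_{p_i}\equiv0\pmod4$. So $i\in\cA\cup\cB$ exactly when $4\mid p_i+1-a_{p_i}$. The class of complex conjugation in $K_1$ shows that each $i$ lies in $\cB$ with probability at least $\theta$. By Chernoff's bound, $\#\cB\ge\theta\lambda/4$ outside a negligible proportion.

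Suppose that $\psi$ is as in Definition \ref{def:generic} for $E^d$. It is unramified at odd primes where $E^d$ is semistable, because inertia acts unipotently there. At $p=p_i$, take a Frobenius element $\sigma$ with $\chi_d(\sigma)=1$ and a generator $\tau$ of tame inertia. The values of $\det(g-1)$ at $g=\tau,\sigma,\sigma\tau$ are $4$, $p+1-a_p$ and $p+1+a_p$. If $\psi(\tau)=1$, then $4\lambda_p$ is a unit, so $4\mid p+1-a_p$. In that case the relation $\psi(\sigma)+\psi(\sigma\tau)=1$ forces $p\equiv1\pmod4$, so $i\in\cA$. Also
\begin{equation}\label{eq:redei}
\psi(\sigma)\equiv\psi(\tau)\,(p_i+1-a_{p_i})/4\pmod2\qquad(i\in\cA\cup\cB).
\end{equation}
Thus $\psi$ cuts out $\Q(\sqrt u)$, where $u=u_0\prod_{i\in I}p_i$ with $I\subseteq\cA$. Here $u_0$ is a squarefree integer composed of $2$, additive primes of $E$, and primes dividing $d_0$. There are $O(2^{3\kappa\lambda})$ choices for $u_0$. Fix one.

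Suppose first that $I\ne\emptyset$. Condition on the Frobenius classes of all $p_i$ in $K_1(\sqrt{u_0},\sqrt{d_0})$, with $\#\cB\ge\theta\lambda/4$. Choosing $p_1,p_2,\dots$ in turn, we see that the Legendre symbols $(p_l/p_i)$ with $l<i$ are independent and uniform. Condition \eqref{eq:redei} prescribes $\prod_{l\in I}(p_l/p_i)$ if $i\notin I$, and $\prod_{l\notin I}(p_l/p_i)$ if $i\in I$. By quadratic reciprocity, these are affine equations over $\F_2$ whose linear parts are distinct rows of the incidence matrix of the complete bipartite graph on $I$ and its complement. That graph is connected, so there is at most one relation among the rows. The equations therefore hold with probability at most $2^{1-\#\cA-\#\cB}$. The sum over $I$ is at most $2^{1-\theta\lambda/4}$.

Suppose next that $I=\emptyset$, so $u_0\ne1$. The group $G_\Q$ is generated by the elements $g$ with $4\mid\det(g-1\mid V(E))$. Indeed, these include all $g$ that act trivially on $E[2]$. If $\#E(\Q)[2]=2$, they also include the inertia group at the prime $\ell$ of Theorem \ref{thm:twist}, which by the theory of the Tate curve acts nontrivially on $E[2]$ and unipotently up to sign on $V(E)$. So some such $g$ has $\chi_{u_0}(g)=-1$. By \eqref{eq:redei}, no $p_i$ has Frobenius class $g$ in $K_1(\sqrt{u_0})$. This has probability at most $(1-\theta/2)^t\le e^{-\theta\lambda/4}$.

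Since $3\kappa<\theta/4$, both bounds remain negligible after summing over $u_0$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:twist}}]
Fix a good box and put $M=\lfloor\theta\lambda/4\rfloor$. Outside a negligible proportion, at least $M$ of the $p_i$ split completely in $K_1$. Condition on the set of these indices, let the first $M$ of the split primes vary, and fix the product $d'$ of all other factors of $d$. This partitions the remaining twists into grids for the curve $E^{d'}$, with $S$ the set of places dividing $2N_Ed'\infty$.

By \eqref{eq:sel2} for $E$, the number $n=(\log D)^{2\delta}$ satisfies \eqref{eq:n}. We have $\#\cP_i\gg(\log D)^{-3}\max\cP_i$, so the grids are admissible. Apply Proposition \ref{prop:decay} with $s=\lfloor2^{-215}\theta\lambda\rfloor$, together with Lemma \ref{lem:generic}. If $\delta$ is small enough, we find that $r_\infty(E^d)\ge2$ for a proportion $O((\log D)^{-\delta})$ of $d$.

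It remains to consider parity. By Monsky \cite{Monsky}, $(-1)^{r_\infty(E^d)}$ is the root number of $E^d$. Its local factor at $p\nmid2N_E$ is the Hilbert symbol $(-1,d)_p$. By the product formula, the root number is $\operatorname{sgn}(d)$ times a function of the class of $d$ in $\prod_{p\mid2N_E}\Q_p^\times/\Q_p^{\times2}$. As $p_1$ varies in its interval, $d$ and $-d$ are equidistributed in the same coset of $\prod_{p\mid2N_E}\Z_p^\times/\Z_p^{\times2}$. So the root number has negligible mean on the union of a good box and its negative. This completes the proof.
\end{proof}

\section{Estimates for isogeny families}\label{sec:fam}

In this section, we check the hypotheses of Theorem \ref{thm:twist} for almost all twist classes and sum over the classes.

\subsection{Setup}

For $N\ge4$, the curve $X_0(N)$ has no rational elliptic points. So each noncuspidal rational point gives one class of curves under quadratic twisting. As in \cite[\S2.1]{MV}, the class contains a model $E_0$ for which no prime satisfies $\ell^2\mid A$ and $\ell^3\mid B$, and
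\begin{equation}\label{eq:ht}
\hht(E_0^d)=d^6\hht(E_0)\qquad(d\text{ squarefree}).
\end{equation}

Let $N\in\{6,8,9\}$. Then $X_0(N)\simeq\mathbb P^1$ has no elliptic points, and its $j$-map has degree $12$. Hence there are coprime integral binary forms $A$ and $B$, of degrees $4$ and $6$, such that the twist classes are those of
\[
y^2=x^3+A(a,b)x+B(a,b),\qquad\gcd(a,b)=1.
\]
Each class arises from $O(1)$ pairs. We omit the finitely many pairs that give cusps or CM curves; they account for $O(X^{1/6})$ members of $\scrE_N(X)$. Let $E_{a,b}$ be the model $E_0$ of the class. Since $\gcd(A(a,b),B(a,b))$ is bounded, $E_{a,b}$ has $O(1)$ additive primes and height $\asymp\max(|a|,|b|)^{12}$. By \eqref{eq:ht}, each dyadic range of $\max(|a|,|b|)$ contributes $O(X^{1/6})$ curves, and
\begin{equation}\label{eq:count}
\#\scrE_N(X)\asymp X^{1/6}\log X.
\end{equation}

\subsection{Selmer groups of twist classes}

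For $N=9$ we need a crude auxiliary bound for class groups. The map $X_0(18)\to X_0(9)$ is a degree $3$ map of projective lines, simply ramified over each of the four cusps. Two cusps are rational and two are quadratic. So there are coprime integral binary cubic forms $F,G$ such that the nonzero $2$-torsion points of $E_{a,b}$ correspond to the roots of $g=aF+bG$. The Wronskian of $F$ and $G$ has four distinct roots, and $\disc g$ is a separable quartic form in $(a,b)$ with factors of degrees $1,1,2$. If $g$ is irreducible, let $\vartheta$ be a root of $g(x,1)$ and put $K_{a,b}=\Q(\vartheta)$.

We write $\lesssim$ for an inequality that holds up to a factor $O((\log H)^{O(1)})$.

\begin{lemma}\label{lem:class}
Let $N=9$. After omitting $O(H^2/\log^2H)$ of the coprime pairs with $|a|,|b|\le H$, we have $\sum_{a,b}\#\Cl(K_{a,b})[2]\lesssim H^2$.
\end{lemma}

\begin{proof}
Let $g_0$ be the leading coefficient of $g$. Omit the $O(H^{2/3})$ pairs with $g$ reducible, and the pairs with $|g_0|<H/\log^2H$ or $|\disc g|<H^4/\log^8H$. Omit also those with $f^2\mid\disc g$ for some $f>\log^9H$. For such a pair, one of the three factors of $\disc g$ is divisible by a square $f_1^2$ with $\log^3H\ll f_1\ll H$. Each $f_1$ confines $(a,b)$ to $O(2^{\omega(f_1)})$ lattices, each with $O(1+H^2/f_1^2)$ coprime pairs in our range. So we have omitted $O(H^2/\log^2H)$ pairs in all.

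We begin as in \cite{BSTTTZ}. Let $K=K_{a,b}$ and $\mathfrak d=\mathcal O_K+\vartheta\mathcal O_K$, so that $\mathfrak d$ has norm $\asymp|g_0|^{-1}$. Comparing discriminants shows that $\Z+\Z\vartheta+\Z\vartheta^2$ has index $\asymp(\disc g/\disc K)^{1/2}\lesssim1$ in $\mathfrak d^2$. Suppose that $\mathfrak a^2=(\alpha)$. By Minkowski's theorem, there is a nonzero $\gamma\in\mathfrak a^{-1}\mathfrak d$ such that all conjugates of $\alpha\gamma^2\in\mathfrak d^2$ are $\lesssim H^{2/3}$. The conjugates of $\vartheta$ and the inverses of their differences are $\lesssim1$. Hence, up to sign and a square factor, $\alpha=c\,q(\vartheta,1)$, where $q$ is a primitive integral binary quadratic form, $c$ is a squarefree integer, and
\[
|c|\,|q|\le P\quad\text{for a fixed }P\lesssim H^{2/3}.
\]
Here $|q|$ is the largest absolute value of a coefficient of $q$. We choose the sign of $c$ to make the norm of $c\,q(\vartheta,1)$ positive. This norm is then a square, so
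\begin{equation}\label{eq:conic}
\Res(aF+bG,q)=cw^2\qquad\text{for some nonzero }w\in\Z.
\end{equation}
The triple $(a,b,q)$ determines $c$ and the class of $\mathfrak a$, so it suffices to count such triples.

The left side of \eqref{eq:conic} is $g(\xi_1)g(\xi_2)$, where $\xi_1,\xi_2$ are root vectors of $q$. As a quadratic form in $(a,b)$ it has content dividing $\Res(F,G)^2$. Its discriminant is
\[
\cD(q)=\bigl(F(\xi_1)G(\xi_2)-F(\xi_2)G(\xi_1)\bigr)^2=\disc(q)R(q)^2,
\]
where $R$ is a ternary quadratic form. The conic $R=0$ consists of the $q$ that divide a member of the pencil, and it is parametrized by the third root of that member. It meets the conic $\disc q=0$ at the four roots of the Wronskian. So both conics are smooth, and they meet transversally.

\emph{Degenerate forms.} If $\disc q=0$, then $c\,q(\vartheta,1)$ is a square and the class is trivial. If $R(q)=0$, then $q$ divides $g_1=a_1F+b_1G$ for some coprime $a_1,b_1$. Only $O(1)$ forms $q$ have $\disc g_1=0$, and they give $O(H^2)$ triples. Otherwise, let $p\nmid\Res(F,G)\disc g_1$ be a prime with $p^k\,\|\,ab_1-a_1b$ and $k\ge1$. Then $p$ is unramified in $K$, and the values of $q$ at primitive $p$-adic root vectors of $g$ have valuations $k,k,0$. As $c\,q(\vartheta,1)$ generates the square of an ideal, $k$ is even.

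Let $h$ be the height of the third root of $g_1$. Then $\max(|a_1|,|b_1|)\asymp h^3$ and $|q|\asymp h^2$, so $h\lesssim H^{1/3}$. There are at most $H^{o(1)}(Hh^3)^{1/2}$ possible values of $ab_1-a_1b$, each attained $O(1+H/h^3)$ times. Summing over the third root gives at most $H^{5/3+o(1)}$ triples.

\emph{Nondegenerate forms.} Let $|q|\asymp Q\le P$ and $\cD(q)\ne0$. Apply Theorem \ref{thm:classical}(c) to \eqref{eq:conic}, with $|\Delta|\asymp|c\cD(q)|$, $\Delta_0\ll|c|$ and $w\ll HQ^{3/2}|c|^{-1/2}$. After summing over $|c|\ll P/Q$, the number of pairs $(a,b)$ for this $q$ is
\[
\lesssim(P/Q)\,\tau(\cD(q))\bigl(1+HQ^{1/2}|\cD(q)|^{-1/3}\bigr).
\]
We claim that
\begin{equation}\label{eq:Dsum}
\sum_{|q|\asymp Q,\ \cD(q)\ne0}\tau(\cD(q))|\cD(q)|^{-1/3}\lesssim Q.
\end{equation}
Granting this, Theorem \ref{thm:classical}(b) bounds the total over dyadic $Q$ by $\lesssim P^3+HP^{3/2}\lesssim H^2$, as required.

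To prove \eqref{eq:Dsum}, restrict $|R(q)|$ and $|\disc q|$ to dyadic ranges whose sizes, in increasing order, are $Y\le Y'\ll Q^2$. Then $|\cD(q)|^{-1/3}\ll Y^{-2/3}Y'^{-1/3}$. The number $\nu$ of such $q$ satisfies
\[
\nu\ll Q(1+Y/Q)(1+Y'/Q),\qquad\nu\ll Q^{1+o(1)}Y,\qquad\nu\ll Q^{1/2+o(1)}YY'.
\]
The first bound compares $\nu$ with a volume, using transversality. The second holds because a fixed nonsingular ternary form takes each value at most $Q^{1+o(1)}$ times in our range. The third is Theorem \ref{thm:classical}(d), since by transversality a common nonzero level set of $R$ and $\disc$ contains no line.

If $Y\ge Q$, then the first bound, H\"older's inequality and Theorem \ref{thm:classical}(b) give $\sum\tau(\cD(q))\lesssim Q^3(YY'/Q^4)^{3/4}$. So this range contributes $\lesssim Q$. If $Y<Q$, use the second bound when $Y'\ge YQ^{1/10}$. Otherwise use the first bound when $Y\ge Q^{1/5}$ and the third when $Y<Q^{1/5}$. Each case contributes $\ll Q^{29/30+o(1)}$, which proves \eqref{eq:Dsum}.
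\end{proof}

\begin{lemma}\label{lem:typical}
Let $N\in\{6,8,9\}$. For all but $O(H^2/\log^2H)$ coprime pairs with $|a|,|b|\le H$, the curve $E=E_{a,b}$ satisfies $\dim\Sel_2(E)+\omega(N_E)\ll\log\log H$, and $\ord_\ell j(E)$ is negative and odd for some odd prime $\ell$. For all pairs, $\dim\Sel_2(E)+\omega(N_E)\ll\log H$.
\end{lemma}

\begin{proof}
The typical bound for $\omega(N_E)$ follows from Theorem \ref{thm:classical}(b) and Markov's inequality. If $E$ has a rational point of order $2$, as it does for $N=6,8$, then $\dim\Sel_2(E)\ll\omega(2N_E)$. Otherwise $2$-descent \cite{BK} gives $\dim\Sel_2(E)\le\dim\Cl(K_{a,b})[2]+O(\omega(2N_E))$. Lemma \ref{lem:class} and Markov's inequality then give the typical bound, and the trivial bound for class numbers gives the bound for all pairs.

The function $j$ has a simple pole at a rational cusp, which we may take to be $b=0$. Then $\ord_\ell j(E)=-\ord_\ell b$ for all $\ell\mid b$ outside a fixed finite set. So the condition on $j$ can fail only if $b$ is a bounded multiple of a square, which happens for $O(H^{3/2})$ pairs.
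\end{proof}

\subsection{Proof of main result}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
Sort the twist classes into dyadic ranges $\max(|a|,|b|)\asymp H$, choosing one pair for each class. In such a range the twists run up to $D\asymp X^{1/6}/H^2$. Discard the $O(\sqrt{\log X})$ ranges in which $\log H$ or $\log D$ can be less than $\sqrt{\log X}$. In the other ranges, discard the exceptional pairs of Lemma \ref{lem:typical}. By \eqref{eq:count}, we have lost a proportion $O((\log X)^{-1/2})$ of $\scrE_N(X)$.

Each remaining curve $E=E_{a,b}$ has $O(1)$ additive primes and satisfies
\[
\dim\Sel_2(E)+\omega(N_E)+\log\log N_E\ll\log\log X\ll\log\log D.
\]
So Theorem \ref{thm:twist} applies for large $X$, and gives the first assertion with error $O((\log X)^{-\delta/2})$.

For the average, \eqref{eq:sel2} gives $r_\infty(E^d)\le\dim\Sel_2(E)+O(\omega(2dN_E))$. By both parts of Lemma \ref{lem:typical}, the mean of $r_\infty^2$ over $\scrE_N(X)$ is $O((\log\log X)^2)$. By the Cauchy--Schwarz inequality, the curves with $r_\infty\ge2$ contribute $O((\log X)^{-\delta/5})$ to the mean of $r_\infty$. The theorem follows with $c=\delta/5$.
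\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:main}}]
For $N=6,8,9$, combine Theorem \ref{thm:main} with the $2$-converse and the fact that the rank is at most $r_\infty$.

Let $N\ge10$. By Mazur \cite{Mazur} and Kenku \cite{Kenku}, either $X_0(N)(\Q)$ is finite or $X_0(N)\simeq\mathbb P^1$. In the second case the $j$-map has degree at least $14$, so there are $O(Y^{1/7})$ classes with $\hht(E_0)\le Y$. In both cases $\sum_{E_0}\hht(E_0)^{-1/6}$ converges. Smith's theorem \cite[Theorem 1.1]{Smith}, restricted to squarefree $d$ by M\"obius inversion, applies to each class. By \eqref{eq:ht} and dominated convergence, $r_\infty=0$ and $r_\infty=1$ each hold for half of the curves. The $2$-converse again finishes the proof.
\end{proof}

\begin{remark}\label{rem:seven}
For $N=7$, Molnar and Voight show that the number of twist classes with $\hht(E_0)\le Y$ is asymptotic to a constant times $Y^{1/6}$. All but finitely many of these classes have no CM and no rational $2$-torsion. So Theorem \ref{thm:twist} and the $2$-converse would give the minimalist conjecture for $N=7$ if one knew that $\dim\Sel_2(E_0)\le(\log\hht(E_0))^{\delta/2}$ for almost all classes. We have not proved this. The argument of Lemma \ref{lem:class} does not apply, because $X_0(14)$ has genus one.
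\end{remark}

\end{document}
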